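\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{conj}[theor]{Conjecture}
\newcommand{\beginProof}{\par{\bf Proof. }}
\newcommand{\finProof}{ {\bf Q.E.D.}\par}
\newcommand{\CO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\ch}{{\rm ch}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\mP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}

\title{Durfee's inequality in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Durfee's inequality $6p_g\leqslant\mu$ for isolated hypersurface singularities of dimension two in every characteristic $p\geqslant 5$. It remains true when the Swan conductor is subtracted from $\mu$. We also show that its analogue for test ideals fails in every characteristic, and we find the optimal bound for the colength of the test ideal in terms of the multiplicity of the Jacobian ideal.
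\end{abstract}

\parindent=0pt
\parskip=5pt

\section{Introduction}

This text establishes three inequalities of Durfee type over an algebraically closed field $k$ of characteristic $p>0$. Let $f$ be a function on a smooth threefold over $k$, with an isolated critical point $o$ at which it vanishes. Let $p_g$ be the geometric genus of the surface $f=0$ at $o$, and let $\mu$ be the colength of the ideal of partial derivatives of $f$. The $\ell$-adic vanishing cycles of $f$ at $o$ are concentrated in degree $2$, and we call their dimension $b$ the Betti number of the Milnor fibre. A theorem of Deligne \cite{De} says that $\mu=b+{\rm Sw}$, where ${\rm Sw}\geqslant0$ is the Swan conductor.

The first inequality, which is our main result, is
$$
6p_g\leqslant b\leqslant\mu .
$$
We prove it for all $p\geqslant5$, and for $p=2,3$ under a condition on the resolution graph (Theorem \ref{main}). This settles the analogue in characteristic $p\geqslant5$ of Durfee's conjecture \cite[Conj. 5.3]{Du}. We have not been able to remove the condition when $p=2,3$. The second inequality is $6p_g\leqslant e$, where $e$ is the multiplicity of the Jacobian ideal on the surface. It holds for all $p$ (Proposition \ref{jac}). The third bounds the colength of the test ideal by a multiple of $e$, in every dimension and for all $p$ (Theorem \ref{test}). Its constant is optimal. For surfaces, the factor $6$ has to be replaced by $6-3/(p+1)$.

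Over the complex numbers, where $b=\mu$, Durfee's conjecture has a long history. Koll\'ar and N\'emethi \cite{KN} proved it when the link is an integral homology sphere, and Enokizono \cite{En} when the exceptional curve of the minimal resolution has non-negative Euler number. K.~Saito \cite{Sa} raised the corresponding question in higher dimension. For recent progress over $\mathbb C$, see \cite{GY} and its references; we claim nothing new in characteristic zero. In positive characteristic, Ma and Zuo \cite{MZ} have compared the Milnor and Tjurina numbers, but we know of no earlier treatment of Durfee's inequality. It does not follow from the complex case by lifting $f$, since a lift generally breaks up the singular point and lowers the geometric genus.

In the appendix we state the inequality that we expect in all dimensions and characteristics. It is neither proved nor used here.

The basic theory of normal surface singularities (resolution, negativity of the intersection form, the fundamental cycle; see \cite{Ar}) is taken for granted, as is the Riemann--Roch theorem for surfaces. Our starting point is Laufer's formula \cite{Lau}. The Zariski decomposition of the logarithmic canonical cycle and local Riemann--Roch for vector bundles on a resolution come from Wahl \cite{Wa1,Wa2}, and the cycle $\Gamma$ below is Fujita's bark \cite{Fu}. Estimating a second Chern class through a line subsheaf of a Frobenius pull-back is a familiar device in work on Bogomolov's inequality; see for instance \cite{Lan}.

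\section{The inequality for the Betti number of the Milnor fibre}

Since $\mu$ is finite, $f$ is determined up to a formal change of coordinates by a finite jet \cite{BGM}. By Artin approximation the change of coordinates can be taken to be \'etale. A general form $G$ of large degree $\delta_0$ on $\mP^3$ with this jet at $o=(1:0:0:0)$ defines a surface $X$ which is smooth away from $o$. We may therefore suppose that $f=G/x_0^{\delta_0}$. The geometric generic fibre $X'$ of the pencil $G=tx_0^{\delta_0}$ is a smooth surface. By proper base change, the $\ell$-adic Euler characteristics satisfy
\begin{equation}\label{euler}
\chi_{\rm top}(X)=\chi_{\rm top}(X')-b=c_2(X')-b .
\end{equation}

Let $\pi:Y\to X$ be a resolution which is an isomorphism away from $o$, and let $E=\sum E_i$ be the reduced exceptional curve. A {\it cycle} is a real linear combination of the $E_i$. We write $K:=K_Y-\pi^*K_X$; this is an integral cycle. We denote by $Y_o$ the inverse image of ${\rm Spec}\,\CO_{X,o}$ in $Y$.

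Let $\CC$ be a coherent sheaf supported on $E$, with associated cycle $[\CC]$. We set
$$
\lambda(\CC):=\deg\ch_2(\CC)=\chi(\CC)+\tfrac12K\cdot[\CC].
$$
This number is additive in exact sequences, and it is the length of $\CC$ if the support is finite. If $\CL$ is a line bundle on $Y_o$ and $D$ is an effective integral cycle, then
\begin{equation}\label{line}
\lambda(\CL/\CL(-D))=\CL\cdot D-\tfrac12D^2 .
\end{equation}
Let $q$ be a power of $p$ and let $F$ be the absolute $q$-th power Frobenius of $Y$. It is flat, and we have $[F^*\CC]=q[\CC]$ and $\lambda(F^*\CC)=q^2\lambda(\CC)$.

Let $N$ be the image of $\pi^*\Omega^1_X$ in $\Omega^1_Y$. Let $W$ be the cycle along which the pull-back of the Jacobian ideal vanishes. The kernel of $\pi^*\Omega^1_{\mP^3}\to N$ is the saturation of the subsheaf generated by $dG$, so there is an exact sequence
$$
0\to\pi^*\CO(-X)\otimes\CO(W)\to\pi^*\Omega^1_{\mP^3}\to N\to0 .
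$$
It gives
\begin{equation}\label{nash}
c_1(N)=\pi^*K_X-W,\qquad \deg\ch_2(N)=\tfrac12K_X^2-c_2(X')-\tfrac12W^2 .
\end{equation}
Moreover $p_g=\chi(\CO_{X'})-\chi(\CO_Y)$, so Noether's formula gives
\begin{equation}\label{noether}
12p_g=c_2(X')-c_2(Y)-K^2 .
\end{equation}

For the rest of this section, $Y$ is the minimal good resolution. It is obtained from the minimal resolution by repeatedly blowing up the points at which the reduced exceptional curve does not have simple normal crossings. Let $g_i$ be the genus of $E_i$, let $v_i:=E_i\cdot(E-E_i)$ be its valence, and let $\nu$ be the number of nodes of $E$. Let $Z$ be the fundamental cycle. We put
$$
\Omega:=\Omega^1_Y(\log E),\qquad M:=K+E,\qquad \CC:=\Omega/N,\qquad A:=[\CC].
$$
The residue along $E_i$ gives an exact sequence
\begin{equation}\label{res}
0\to\Omega^1_{E_i}\big(\log (E-E_i)|_{E_i}\big)\to\Omega|_{E_i}\to\CO_{E_i}\to0,
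\end{equation}
whose first term has degree $M\cdot E_i=2g_i-2+v_i$. A function vanishing at $o$ vanishes along $Z$, and so does its differential as a section of $\Omega$. Hence
\begin{equation}\label{incl}
N\subseteq\Omega(-Z).
\end{equation}

\begin{lemma}\label{rr}
The equalities
\begin{align}
b+1+M^2&=\lambda(\CC)+M\cdot A-\tfrac12A^2,\label{rr1}\\
2b-12p_g&=(b+1+M^2)-3M\cdot E+E^2+\nu-2\label{rr2}
\end{align}
hold.
\end{lemma}
\beginProof
By \eqref{euler} we have $c_2(\Omega)=\chi_{\rm top}(Y\setminus E)=c_2(X')-b-1$. Together with \eqref{nash}, this gives $A=M+W$ and $\lambda(\CC)=b+1+\frac12M^2+\frac12W^2$, whence \eqref{rr1}.

Next, $c_2(Y)=c_2(\Omega)+\chi_{\rm top}(E)$, so \eqref{noether} becomes Laufer's formula
$$
12p_g=b+1-\chi_{\rm top}(E)-K^2 .
$$
We obtain \eqref{rr2} by substituting $K=M-E$ and $\chi_{\rm top}(E)=\nu-M\cdot E$.
\finProof

We therefore need a lower bound for $\lambda(\CC)$. By \eqref{res}, the bundle $\Omega$ is nef on every $E_i$ except the rational curves of valence at most $1$. We now study these curves.

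If $E$ is a chain of rational curves then $p_g=0$ by Artin's criterion \cite{Ar}. There is then nothing to prove, and we exclude this case. A {\it tail} is a maximal chain $T=C_1+\dots+C_r$ of rational components of $E$ in which $C_1$ has valence $1$ and the other $C_j$ have valence $2$. We call $C_1$ the end of $T$. We write $C_{r+1}$ for the component outside $T$ which meets $C_r$, and we say that $T$ is attached to it.

The curves of a tail have self-intersection at most $-2$. Indeed, a rational $(-1)$-curve in $E$ is the exceptional curve of one of our blow-ups and contains no later centre. It thus either has valence at least $3$, or comes from a node of a single component and lies on a loop of the dual graph.

The {\it determinant} of $T$ is $n_T:=\det(-C_i\cdot C_j)_{1\leqslant i,j\leqslant r}\geqslant2$. We call $T$ {\it wild} if $p$ divides $n_T$. Let $\Gamma_T$ be the cycle supported on $T$ which has the same intersection numbers with $C_1,\dots,C_r$ as $M$, namely $-1,0,\dots,0$. The coefficient of $C_j$ in $\Gamma_T$ is the determinant of the chain $C_{j+1}+\dots+C_r$ divided by $n_T$. All the coefficients thus lie strictly between $0$ and $1$, that of $C_r$ is $1/n_T$, and $\Gamma_T^2>-1$.

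We put $\Gamma:=\sum_T\Gamma_T$ and $P:=M-\Gamma$. The cycle $P$ is orthogonal to the curves of the tails. Let $I$ be the set of indices $i$ such that $E_i$ lies in no tail. For $i\in I$ we set
$$
\kappa_i:=P\cdot E_i=2g_i-2+v_i-\sum_T\frac1{n_T},\qquad
w_i:=\sum_{T\ {\rm wild}}\frac1{n_T},
$$
where the sums are over tails attached to $E_i$. Let $B$ be the cycle orthogonal to the curves of the tails such that $B\cdot E_i=-w_i$ for $i\in I$.

We say that $E$ is a {\it star} if it consists of a rational curve of valence $3$ and three tails. If $E$ is not a star, then each $E_i$ with $i\in I$ satisfies
\begin{equation}\label{half}
2g_i-2+v_i\geqslant\tfrac12\,\#\{\text{tails attached to }E_i\}.
\end{equation}
This is clear if $g_i\geqslant1$ or $v_i\geqslant4$. A rational curve of valence $3$ carries at most two tails, and one of valence $2$ carries none, by maximality. In particular $\kappa_i\geqslant0$. A star with $\sum1/n_T>1$ has the graph of a complex quotient singularity \cite{Br}, so again $p_g=0$ by Artin's criterion. We exclude this case as well. From now on, $\kappa_i\geqslant0$ for all $i\in I$.

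\begin{lemma}\label{tail}
For each tail $T$, the bundle $\Omega|_T$ has a nowhere vanishing section $\sigma_T$ whose residue along $C_{r+1}$ at the point $C_r\cap C_{r+1}$ is the image of $n_T$ in $k$.
\end{lemma}
\beginProof
The sequence \eqref{res} splits on each $C_j$ with $j\leqslant r$. So $\Omega|_{C_1}$ has a section with residue $1$, and $\Omega|_{C_j}$ is trivial for $2\leqslant j\leqslant r$. The section thus extends, one curve at a time, to a nowhere vanishing section $\sigma_T$ on $T$.

Its residue along $C_j$ is a constant $\rho_j$. Let $\rho_{r+1}$ be the residue in the statement, and put $\rho_0=0$. Fix $j\leqslant r$. Choose a rational function $t$ on $Y$ with divisor $C_j+D$, where $D$ avoids the nodes of $E$ on $C_j$. Then $\sigma_T-\rho_j\,dt/t$ is a rational $1$-form on $C_j$. Its residues at the nodes add up to $\rho_{j-1}+\rho_{j+1}$. Its other residues add up to $-\rho_j\,D\cdot C_j=\rho_jC_j^2$. Hence
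$$
\rho_{j+1}=-C_j^2\,\rho_j-\rho_{j-1}.
$$
This is the recursion satisfied by the determinants of the chains $C_1+\dots+C_j$.
\finProof

\begin{lemma}\label{gen}
There is a constant $c_0$, depending only on $E$, with the following property. Let $\CF$ be a vector bundle on $Y_o$ such that each $\CF|_{E_i}$ is an extension of line bundles of degree at least $c_0$. Then $\CF$ is generated by its global sections.
\end{lemma}
\beginProof
Suppose first only that the degrees on $E_i$ exceed $2g_i-2-E_i^2$. A non-zero effective integral cycle $D$ has a component $E_i$ with $D\cdot E_i<0$. The kernel of $\CF|_D\to\CF|_{D-E_i}$ is $\CF(E_i-D)|_{E_i}$, and its $H^1$ vanishes. By induction $H^1(\CF|_D)=0$. The theorem on formal functions then gives $H^1(Y_o,\CF)=0$.

If $c_0$ is large, this applies to every $\CF(-E_j)$, and every $\CF|_{E_j}$ is globally generated. So $\CF$ is generated at each point of $E$, and hence on $Y_o$.
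\finProof

In the next lemma $q$ runs over the powers of $p$, and the implied constants are independent of $q$.

\begin{lemma}\label{sub}
There are integral cycles $B_q=qB+O(1)$ and exact sequences on $Y_o$
$$
0\to\CO(B_q)\to F^*\Omega\to\mathcal I_q\otimes\CO(qM-B_q)\to0,
$$
where $\mathcal I_q$ is an ideal sheaf of colength $O(q)$.
\end{lemma}
\beginProof
Let $V:=\lceil q\Gamma\rceil$. For each tail, $F^*(\Omega|_T/\CO_T\sigma_T)$ is a line bundle on the scheme $qT$. We have $V\leqslant q\sum_TT$, so these line bundles restrict to an invertible quotient of $F^*\Omega|_V$. Let $\CE\subseteq F^*\Omega$ be the kernel of the map onto this quotient.

Near a point of $T$, choose a basis $e_1,e_2$ of $\Omega$ with $e_1|_T=\sigma_T$, and an equation $h$ of $V$. Then $\CE$ is free with basis $F^*e_1,\ hF^*e_2$. In particular $\det\CE\simeq\CO(qM-V)$ on $Y_o$, and the coefficient of $F^*e_1$ defines a surjection $\CE\to\CO_V$.

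Let $E_i$ lie in a tail. Then $\CE|_{E_i}$ is an extension of $\CO_{E_i}$ by a line bundle of degree $(q\Gamma-V)\cdot E_i=O(1)$.

Let $i\in I$, and let $\rho:\Omega|_{E_i}\to\CO_{E_i}$ be the residue. Near the point at which a tail $T$ is attached, the image of $\CE|_{E_i}$ under $F^*\rho$ is the ideal $(\rho(e_1)^q,\,h\rho(e_2)^q)$. We apply Lemma \ref{tail}. If $T$ is not wild, this is the unit ideal. If $T$ is wild, then $\rho(e_1)$ vanishes at the point and $\rho(e_2)$ does not, so the ideal has colength $\lceil q/n_T\rceil$. Thus $\CE|_{E_i}$ is an extension of a line bundle of degree $-qw_i+O(1)$ by one of degree $q(\kappa_i+w_i)+O(1)$.

Fix an integral cycle $\Theta$ with $\Theta\cdot E_i<0$ for all $i$, and put $B_q:=\lfloor qB\rfloor+a\Theta$. Recall that $\kappa_i$ and $w_i$ are non-negative. If the integer $a$ is large enough, independently of $q$, then Lemma \ref{gen} applies to $\CE(-B_q)$. This bundle has rank $2$, so a general section $s$ has no zero on the curve $E$, and hence none on $Y_o$. Moreover the image of $s$ in $\CO_V(-B_q)$ is non-zero on each component of $V$.

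We now view $s$ as a section of $F^*\Omega(-B_q)$. Near a tail we have $s=uF^*e_1+vhF^*e_2$, where $u$ and $v$ generate the unit ideal. The zero scheme of $s$ is therefore defined by $(u,h)$. Its length is $-B_q\cdot V$, which is $O(q)$ because $B\cdot V=0$. The Koszul complex of $s$ is the required sequence.
\finProof

\begin{lemma}\label{bog}
There are cycles $D_1,D_2\geqslant Z$ such that $D_1+D_2=A$ and
$$
\lambda(\CC)\geqslant(M-B)\cdot D_1+B\cdot D_2-\tfrac12(D_1^2+D_2^2).
$$
\end{lemma}
\beginProof
Put $\CQ:=\CO(qM-B_q)$. The image of $F^*N$ in $\CQ$ has finite colength in $\CQ(-D_{1,q})$ for some integral cycle $D_{1,q}$. Likewise $F^*N\cap\CO(B_q)$ has finite colength in $\CO(B_q-D_{2,q})$ for some $D_{2,q}$. We have $D_{1,q}+D_{2,q}=qA$, and both cycles are at least $qZ$ by \eqref{incl}. Additivity and \eqref{line} give
$$
q^2\lambda(\CC)\geqslant(qM-B_q)\cdot D_{1,q}+B_q\cdot D_{2,q}
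-\tfrac12(D_{1,q}^2+D_{2,q}^2)-\len(\CO/\mathcal I_q).
$$
The cycles $D_{j,q}/q$ are bounded. We divide by $q^2$ and pass to the limit along a subsequence.
\finProof

We also need an estimate that involves only the resolution graph. Put
$$
\Psi:=\Gamma^2+3M\cdot(Z-E)-3Z^2+E^2+\nu .
$$

\begin{lemma}\label{graph}
We have $\Psi\geqslant1$, and $\Psi>1$ if $E$ has a tail.
\end{lemma}
\beginProof
Write $\alpha(D):=K\cdot D+D^2$, so that $M\cdot E=\alpha(E)$. Then
$$
\Psi=\Gamma^2+\nu+K\cdot(Z-E)+2\big(\alpha(Z)-\alpha(E)\big)+3E\cdot Z-5Z^2 .
$$
Since $(Z-E)\cdot Z\leqslant0$, we have $3E\cdot Z-5Z^2\geqslant-2Z^2\geqslant2$.

Let $K^0,E^0,Z^0$ be the cycles corresponding to $K,E,Z$ on the minimal resolution. The cycle $Z$ is the pull-back of $Z^0$, and $K^0$ is non-negative on the exceptional curves. So $K\cdot Z=K^0\cdot Z^0\geqslant K^0\cdot E^0$. One passes from $E^0$ to $Z^0$ by repeatedly adding to a cycle $D$ a component $C$ with $D\cdot C>0$. Such a step changes $\alpha$ by $\alpha(C)+2D\cdot C\geqslant0$. Hence $\alpha(Z)=\alpha(Z^0)\geqslant\alpha(E^0)$.

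Let $m_1,\dots,m_l\geqslant2$ be the multiplicities of the reduced exceptional curve at the successive centres leading to $Y$. The $j$-th blow-up raises $K\cdot E$ by $m_j-1$ and lowers $\alpha(E)$ by $(m_j-1)(m_j-2)$. If $E^0$ has $n_0$ components, then $\nu\geqslant n_0+l-1$ because $E$ is connected. Collecting terms, we get
$$
\Psi\geqslant1+n_0+\Gamma^2+\sum_j(m_j-2)(2m_j-3)\geqslant1+n_0+\Gamma^2+3l_3,
$$
where $l_3$ is the number of indices with $m_j\geqslant3$.

Since $\Gamma_T^2>-1$, it remains to see that there are at most $n_0+2l_3$ tails. At most $n_0$ ends come from $E^0$. Let $C$ be an end created by one of the blow-ups. As $C^2\leqslant-2$, some later centre lies on $C$; consider the last one. If its multiplicity were $2$, the curve would consist there of $C$ and a smooth branch tangent to $C$. The blow-up would then produce a triple point on $C$, and thus a further centre. So the multiplicity is at least $3$. Finally, a centre lies on at most two of the curves created before it.
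\finProof

We can now put the pieces together. For cycles $S_1,S_2$ write
$$
Q(S_1,S_2):=-(S_1^2+S_1\cdot S_2+S_2^2)\geqslant0 .
$$
Take $D_1,D_2$ from Lemma \ref{bog} and set $S_j:=D_j-Z\geqslant0$. Using \eqref{rr1} and $Z\cdot S_j\leqslant0$, we find
\begin{align*}
b+1+M^2&\geqslant M\cdot(2D_1+D_2)+B\cdot(D_2-D_1)+Q(D_1,D_2)\\
&\geqslant3M\cdot Z-3Z^2+M\cdot(2S_1+S_2)+B\cdot(S_2-S_1)+Q(S_1,S_2).
\end{align*}
Decompose $S_j=S_j'+U_j$, where $U_j$ is supported on the tails and $S_j'$ is orthogonal to their components. For $i\in I$, the coefficient $s_{ji}$ of $E_i$ in $S'_j$ is the same as in $S_j$, so it is non-negative. The last three terms above add up to $\Phi+\Phi'$, where
\begin{align*}
\Phi&:=\sum_{i\in I}\big((2\kappa_i+w_i)s_{1i}+(\kappa_i-w_i)s_{2i}\big)+Q(S_1',S_2'),\\
\Phi'&:=\Gamma\cdot(2U_1+U_2)+Q(U_1,U_2)=\Gamma^2+Q(U_1-\Gamma,U_2)\geqslant\Gamma^2 .
\end{align*}
With \eqref{rr2} this gives
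\begin{equation}\label{final}
2b-12p_g\geqslant\Psi+\Phi-2 .
\end{equation}

No restriction on $p$ has been used so far. Suppose now that every wild tail has determinant at least $4$. Put $c_T:=2/n_T$ if $T$ is wild and $c_T:=1/n_T$ otherwise. Then $c_T\leqslant1/2$ for every tail, and
$$
\kappa_i-w_i=2g_i-2+v_i-\sum_{T\text{ attached to }E_i}c_T .
$$
If $E$ is not a star, this number is non-negative by \eqref{half}. So $\Phi\geqslant0$, and Lemma \ref{graph} gives $\Psi+\Phi>0$.

Let $E$ be a star with central curve $E_i$, and let $c_1,c_2,c_3$ be the three numbers $c_T$. Put $\delta:=w_i-\kappa_i=c_1+c_2+c_3-1$. If $\delta\leqslant0$ we conclude as before. Otherwise the number $u$ of wild tails is at least $1$. We have $S_j'=s_{ji}E_i'$, where $E_i'$ is the cycle orthogonal to the curves of the tails with coefficient $1$ along $E_i$. Let $n$ be the least common multiple of the three determinants. The number $\varepsilon:=-(E_i')^2=-E_i'\cdot E_i$ is a positive integer multiple of $1/n$. Hence
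$$
\Phi\geqslant-\delta s_{2i}+\varepsilon s_{2i}^2\geqslant-\frac{\delta^2}{4\varepsilon}\geqslant-\frac{\delta^2n}4 .
$$
The product of the determinants is $2^u/(c_1c_2c_3)$, and $u$ of them are divisible by $p$. So $n\leqslant2/(c_1c_2c_3)$. We also have $\delta\leqslant4c_1c_2c_3$: both sides are affine in each variable, and the inequality holds at the vertices of $[0,1/2]^3$. It follows that $\Phi\geqslant-2\delta\geqslant-1$. A star has tails, so $\Psi>1$, and again $\Psi+\Phi>0$.

By \eqref{final}, the even integer $2b-12p_g$ is thus greater than $-2$ in every case. We have proved the following.

\begin{theor}\label{main}
Let $f$ be a function on a smooth threefold over an algebraically closed field of characteristic $p\geqslant5$, vanishing at an isolated critical point. Then
$$
6p_g\leqslant b=\mu-{\rm Sw}\leqslant\mu .
$$
The same holds for $p=2$ and $p=3$ if the minimal good resolution has no tail of determinant $p$.
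\end{theor}

The constant $6$ cannot be increased. For $f=x^m+y^m+z^m$ with $m$ prime to $p$, we have $b=\mu=(m-1)^3$ and $6p_g=m(m-1)(m-2)$. In this example \eqref{final} is an equality.

{\bf Remark.} By Laufer's formula, $b$ depends only on the surface singularity, whereas $\mu$ depends on the equation. For instance, let $f=xy+z^p+z^m$ with $m>p$ prime to $p$. Then $b=p-1$ and $\mu=m-1$.

\section{The inequality for the multiplicity of the Jacobian ideal}

In this section $p$ is arbitrary and $Y$ is the minimal resolution of $X$. Formulas \eqref{nash} and \eqref{noether} still apply. They show that $\CC_0:=\Omega^1_Y/N$ has cycle $K+W\geqslant0$, and that
\begin{equation}\label{min}
12p_g=\lambda(\CC_0)-\tfrac12(3K^2+W^2).
\end{equation}
This time we bound $\lambda$ from above.

Let $e$ be the multiplicity of the Jacobian ideal in $\CO_{X,o}$. In general linear coordinates $x,y,z$, the derivatives $f_y,f_z$ generate a reduction of this ideal. Their divisors on $Y_o$ are $W+\Pi_y$ and $W+\Pi_z$, where $\Pi_y$ and $\Pi_z$ have no exceptional component. Hence $W\cdot E_i\leqslant0$ for all $i$, and
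$$
e=\Pi_y\cdot(W+\Pi_z)=-W^2+\Pi_y\cdot\Pi_z .
$$

The form $dx$ has no zero on $Y_o\setminus E$. It gives an exact sequence
$$
0\to\CO(D)\to\Omega^1_Y\to\mathcal I\otimes\CO(K-D)\to0,
$$
where $D$ is an effective cycle and $\mathcal I$ has finite colength. The second map is the exterior product with $dx$. Up to sign, $dx\wedge dy$ and $dx\wedge dz$ are $f_z$ and $f_y$ times a generator of $\omega_X$. So the image of $N$ is a subsheaf of $\CO(-W)$ of colength $\Pi_y\cdot\Pi_z=e+W^2$. The sheaf $N\cap\CO(D)$ contains $\CO\,dx$, and the two are equal because $[\CC_0]=K+W$. We can thus compute
$$
\lambda(\CC_0)=\tfrac12D^2+\tfrac12\big((K-D)^2-W^2\big)+e+W^2-\len(\CO/\mathcal I).
$$
Now $K\cdot E_i\geqslant0$ for all $i$, so \eqref{min} gives
$$
12p_g=e-K^2+D^2-K\cdot D-\len(\CO/\mathcal I)\leqslant e-K^2 .
$$
Finally $W^2-K^2=(K+W)\cdot(W-K)\leqslant0$, so that $-K^2\leqslant-W^2\leqslant e$. This yields the

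\begin{prop}\label{jac}
In every characteristic $p$, the inequality $6p_g\leqslant e$ holds.
\end{prop}

\section{The inequality for the test ideal}

The geometric genus is also the colength of $\pi_*\omega_Y$ in $\omega_X$. In positive characteristic the usual substitute for $\pi_*\omega_Y$ is the test ideal, and it is natural to ask whether the preceding inequalities hold for its colength. We shall see that they do not.

Let $d\geqslant3$, let $S:=k[[x_1,\dots,x_d]]$ and let $\fm$ be its maximal ideal. Suppose that $R:=S/(f)$ has an isolated singularity. The inverse image $\tau\subseteq S$ of the test ideal of $R$ is the smallest ideal strictly containing $(f)$ such that $f^{p-1}\tau\subseteq\tau^{[p]}$. It has finite colength (see \cite{ST} for these facts). We write $g_F$ for this colength and $e$ for the multiplicity of the Jacobian ideal in $R$. We put
$$
a_0:=\binom{p+d-2}{d},\qquad a_1:=\binom{p+d-2}{d-1},\qquad c_{p,d}:=\frac{a_0}{p^d-a_1}.
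$$
Thus $a_0$ is the number of monomials of degree less than $p-1$, and $a_1<p^d$ is the number of monomials of degree $p-1$.

We shall differentiate powers of $f$ inside a Frobenius power of an ideal, as is done in \cite[Lemma 3.3]{BS}; see also \cite{KLZ}. In general linear coordinates, $\fq:=(\partial_1f,\dots,\partial_{d-1}f)R$ is a parameter ideal of colength $e$. Let $h\in\tau$, and let $\beta\in\mathbb N^{d-1}$ satisfy $|\beta|=j\leqslant p-1$. The ideal $\tau^{[p]}$ is stable under derivations, so it contains
$$
\partial^\beta(hf^{p-1})\equiv(p-1)\cdots(p-j)\,h\,\prod_i(\partial_if)^{\beta_i}\,f^{p-1-j}\pmod{f^{p-j}}.
$$
The numerical factor is non-zero, and $\tau^{[p]}$ also contains $f^p$. Filtering $S/\tau^{[p]}$ by the powers of $f$, we obtain
$$
p^dg_F=\len(S/\tau^{[p]})\leqslant\sum_{j=0}^{p-1}\len(R/\tau\fq^j).
$$
The ideal $\fq^j$ has colength $e\binom{j+d-2}{d-1}$ and is generated by $\binom{j+d-2}{d-2}$ elements. Summing over $j$ gives $p^dg_F\leqslant a_0e+a_1g_F$, that is, $g_F\leqslant c_{p,d}\,e$.

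We now test this bound on $f=x_1^{q+1}+\dots+x_d^{q+1}$, where $q=p^r$. These are among the extremal forms of \cite{Kad}. Here $\mu=q^d$ and $e=(q+1)q^{d-1}$.

Let $\fb$ be the smallest ideal such that $f^{q-1}\in\fb^{[q]}$. It strictly contains $(f)$. We have $f^{pq-1}\in\fb^{[pq]}$, so the flatness of Frobenius gives
$$
f^{q-1}\in(\fb^{[pq]}:f^{(p-1)q})=(\fb^{[p]}:f^{p-1})^{[q]}.
$$
Therefore $f^{p-1}\fb\subseteq\fb^{[p]}$, and $\tau\subseteq\fb$. Moreover $f\in\fm^{[q]}$ and $f^{q-1}=\prod_{i<r}(f^{p-1})^{p^i}$, so
$$
\fb\subseteq\fa_r:=\prod_{i=0}^{r-1}(\fm^{p-1})^{[p^i]} .
$$
The ideal $\fa_r$ is a generalized Frobenius power of $\fm$ in the sense of \cite{HTW}.

Let $L_r$ be the colength of $\fa_r$, with $L_0=0$. Write an exponent vector as $\gamma=p^{r-1}\gamma'+\gamma''$, where the entries of $\gamma''$ lie in $[0,p^{r-1})$. The monomial $x^\gamma$ lies outside $\fa_r$ exactly when either $|\gamma'|<p-1$, or $|\gamma'|=p-1$ and $x^{\gamma''}\notin\fa_{r-1}$. So $L_r=a_0p^{d(r-1)}+a_1L_{r-1}$, and
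$$
g_F\geqslant L_r=c_{p,d}\,(q^d-a_1^r).
$$
We record the outcome of the two computations.

\begin{theor}\label{test}
Every isolated hypersurface singularity in $d\geqslant3$ variables in characteristic $p$ satisfies $g_F\leqslant c_{p,d}\,e$. For $f=\sum_i x_i^{p^r+1}$, both $g_F/e$ and $g_F/\mu$ tend to $c_{p,d}$ as $r\to\infty$.
\end{theor}

For surfaces we find $1/c_{p,3}=6-3/(p+1)$. For $d\geqslant4$ we have $d!\,a_0\geqslant p^d$, so $c_{p,d}>1/d!$ in this case too. The inequality $d!\,g_F\leqslant\mu$ is therefore false for every $p$ and every $d\geqslant3$. In particular, $p_g$ cannot be replaced by $g_F$ in Theorem \ref{main} or in Proposition \ref{jac}.

\section{Appendix: a conjectural inequality in all dimensions}

Let $f$ be a function on a smooth $k$-variety of dimension $d\geqslant3$, vanishing at an isolated critical point. Let $b$ be the dimension of its space of vanishing cycles, and let $X$ be the germ of the hypersurface $f=0$. Define $p_g$ as the largest colength of $\pi_*\omega_Y$ in $\omega_X$, where $\pi:Y\to X$ runs over the proper birational morphisms with $Y$ normal. Each $\pi_*\omega_Y$ is stable under the trace of Frobenius, so it contains $\tau\omega_X$. Theorem \ref{test} thus gives $p_g\leqslant c_{p,d}\,e$. We expect more.

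\begin{conj}
In every characteristic, $d!\,p_g\leqslant b$.
\end{conj}

This is the analogue in characteristic $p$ of Saito's question \cite{Sa}. Theorem \ref{main} proves it for $d=3$ and $p\geqslant5$.

\end{document}
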